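\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathcal I}
\newcommand{\G}{\mathcal G}
\newcommand{\Con}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\bi}{\mathbf i}
\newcommand{\step}[1]{\smallskip\noindent{\it Step #1.}}
\allowdisplaybreaks

\title[Large deviations of a tagged particle in ASEP]{The full large deviation principle for a tagged particle in asymmetric simple exclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X_N$ be the position at time $N$ of a tagged particle in the nearest-neighbor exclusion process on $\Z$, with jump rates $p>q>0$, started from a Bernoulli measure of density $\rho$. Sethuraman and Varadhan found the upper tail large deviations of $X_N/N$ and left the lower tail open.

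We prove the large deviation principle on the whole line, with an explicit rate function, for all such $p,q$ and all $0<\rho<1$. The densities on the two sides of the particle may also differ. The rate function is never convex. In the lower tail it is Poissonian down to a threshold velocity, below which the deviation is produced by a macroscopic empty interval. In the stationary case, it has a concave corner at the threshold if $\rho<\sqrt q/(\sqrt p+\sqrt q)$, and a jump if $\rho$ exceeds this value.
\end{abstract}

\maketitle

\section{Introduction}

In the asymmetric simple exclusion process (ASEP), particles on $\Z$ try to step right at rate $p$ and left at rate $q=1-p$. An attempt succeeds only if the target site is empty. On local functions of $\eta\in\{0,1\}^\Z$ the generator is
$$\mathcal Lf(\eta)=\sum_{x\in\Z}\big\{p\,\eta(x)(1-\eta(x+1))+q\,\eta(x+1)(1-\eta(x))\big\}\big(f(\eta^{x,x+1})-f(\eta)\big),$$
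where $\eta^{x,x+1}$ is $\eta$ with the values at $x$ and $x+1$ swapped. Throughout,
$$0<q<p,\qquad \gamma=p-q,\qquad \tau=q/p .$$

Place a particle at the origin, and occupy the other sites independently with probability $\rho\in(0,1)$. The position $X_N$ at time $N$ of the particle that starts at the origin satisfies $X_N/N\to\gamma(1-\rho)$. We ask for the exponential decay rates of the probabilities of
$$E_A=\{X_N\ge AN\}\qquad\text{and}\qquad F_A=\{X_N\le AN\}.$$
For $E_A$ the answer is the main theorem of Sethuraman and Varadhan \cite{SV}. Here we find the answer for $F_A$, for every $A$, and so obtain the full large deviation principle. We also identify a transition in the behavior of the system conditioned on $F_A$.

\medskip
\noindent{\bf Plan of the article.}
Sections \ref{s:earlier} and \ref{s:discussion} review earlier work and describe the results informally. Precise statements are in Section \ref{s:results}, and the tools are in Section \ref{s:prelim}. Lower and upper bounds for $F_A$ are proved in Sections \ref{s:lb} and \ref{s:ub}. Section \ref{s:upper} treats $E_A$, and Section \ref{s:proofs} completes the proofs.

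\subsection{Earlier work}\label{s:earlier}
The gaps between particles form a series of queues, a fact used by Kipnis \cite{Kipnis} to prove the central limit theorem for $X_N$. When $q=0$, Burke's theorem shows that $X$ is a Poisson process of rate $1-\rho$. When $q>0$, Ferrari and Fontes \cite{FF1,FF2} showed that $X$ is a Poisson process of rate $\gamma(1-\rho)$ up to an error with some finite exponential moment. This does not determine the large deviations.

The upper tail rate is computed in \cite[Corollary 2.10]{SV}. For the lower tail, \cite[Propositions 2.4, 2.5]{SV} give lower bounds on the probability, with costs
\begin{align*}
\mathcal J_1(A)&=(\gamma-A)\log\frac{\gamma-A}{\gamma\rho}+A\log\frac{A}{\gamma(1-\rho)},&&0<A<\gamma(1-\rho),\\
\mathcal J_2(A)&=\I^Z(A)+(A-\gamma)\log(1-\rho),&&A<0.
\end{align*}
Here $\I^Z$ is the rate function of a single free particle. The authors expect that these bounds are not sharp, and suggest that the rate is Poissonian near the typical velocity. They also give a nonexplicit upper bound, the Legendre transform of the pressure, and note that it would be sharp if the pressure were essentially smooth. To our knowledge, the lower tail rate has not been determined since.

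Related results include large deviations of a tagged particle in symmetric exclusion \cite{SV13,IMS}, large deviations of the ASEP current from step initial data \cite{DasZhu}, and tail estimates for the current in stationary ASEP \cite{LS}. For finite open zero-range systems, Harris, R\'akos and Sch\"utz \cite{HRS} found that current fluctuations change character when a large queue builds up. The transition below is of a similar nature.

\subsection{Discussion of main results}\label{s:discussion}
There is a threshold $A_*\ge0$ that separates two mechanisms. We describe them in the stationary case.

\smallskip
{\it Poisson regime: $A_*\le A<\gamma(1-\rho)$.} The particles ahead hold the tagged particle back, and those behind pile up at no cost. The rate is that of a Poisson process of intensity $\gamma(1-\rho)$, which confirms the suggestion in \cite{SV}.

\smallskip
{\it Vacuum regime: $A<A_*$.} The tagged particle starts with a macroscopic empty interval behind it and travels alone. The particles behind must now be restrained separately, and the cheapest way is to make their front advance at speed $\gamma(1-\rho)$. Emptying an interval and tilting the tagged particle is the strategy of \cite[Proposition 2.5]{SV}. Restraining the front is one new ingredient. The other is that, at high density, the tagged particle may travel alone for only part of the time.

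\smallskip
At low density $A_*>0$, so the Poisson formula fails even for some positive velocities. At high density $A_*=0$, and moving back by $\epsilon N$ is exponentially less likely than staying put, at a rate that does not vanish with $\epsilon$. The costs $\mathcal J_1,\mathcal J_2$ are strictly larger than the true rate throughout their ranges. The pressure is not differentiable, and its Legendre transform is not the rate function.

Because the rate function is not convex, the upper bound needs a case distinction. If a fixed large number of neighbors of the tagged particle come close together at some time, we show that the Poisson cost must be paid. This uses product eigenmeasures of the tilted generator, of the kind found in \cite{HRS}. If they never do, we construct a supermartingale that charges the vacuum cost. It is a truncated sum of Sch\"utz's duality functions \cite{Schutz} (see also \cite{BCS}), weighted by a bound state, or `string', from the Bethe ansatz. No hydrodynamic large deviation principle is used.

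\section{Results}\label{s:results}

We allow two densities. Under $\P$ the origin is initially occupied, and the other sites are occupied independently, with probability $\rho_-$ on the left and $\rho_+$ on the right. We assume $\rho_\pm\in(0,1)$ and put $\sigma_\pm=1-\rho_\pm$.

\subsection{The large deviation principle}
For a free particle, let
$$\psi(c)=pc+\frac qc-1,\qquad \I^Z(A)=\sup_{c>0}\{A\log c-\psi(c)\}.$$
The supremum is attained at $c_A=(A+\sqrt{A^2+4pq})/2p$, the positive root of $pc-q/c=A$. For $0<s\le1$, the rate function of a Poisson process of intensity $\gamma s$ is
$$J_s(A)=A\log\frac{A}{\gamma s}-A+\gamma s\quad(A\ge0),\qquad J_s(A)=\infty\quad(A<0).$$
Define the increasing function $\kappa(s)=q/(p-\gamma s)$, which is less than $1$ for $s<1$. Set
$$\sigma_*=\min\{\sigma_-,\sigma_+\},\qquad \kappa_*=\kappa(\sigma_*),\qquad A_1=p\kappa_*-q/\kappa_*,\qquad A_2=\gamma\sigma_*\kappa_* .$$
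Then $A_2-A_1=q/\kappa_*-q>0$. The vacuum cost is
\begin{align}\label{V}
V(A)&=\gamma\rho_-+A\log\sigma_-+\sup_{0<c\le\kappa_*}\{A\log c-\psi(c)\}\\
&=\gamma\rho_-+A\log\sigma_-+\begin{cases}\I^Z(A)&\text{for }A\le A_1,\\ A\log\kappa_*-\psi(\kappa_*)&\text{for }A\ge A_1.\end{cases}\nonumber
\end{align}
If $V(0)\ge\gamma\sigma_+$, put $A_*=0$. Otherwise, let $A_*$ be the solution of $V(A)=J_{\sigma_+}(A)$ in $(0,A_2)$, which exists and is unique by Lemma \ref{l:shape}.

\begin{thm}\label{t:main}
As $N\to\infty$, the laws of $X_N/N$ satisfy a large deviation principle on $\R$, with speed $N$ and good rate function
$$I(A)=\begin{cases}
V(A)&\text{for }A<A_*,\\
J_{\sigma_+}(A)&\text{for }A_*\le A\le\gamma,\\
\I^Z(A)-A\log\sigma_+-\gamma\rho_+&\text{for }A\ge\gamma.
\end{cases}$$
Moreover, $\frac1N\log\P(F_A)\to-I(A)$ for every $A<\gamma\sigma_+$, and $\frac1N\log\P(E_A)\to-I(A)$ for every $A>\gamma\sigma_+$. The function $I$ is not convex.
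\end{thm}

When $\rho_-=\rho_+$, the limit for $E_A$ is the theorem of \cite{SV}.

\subsection{The stationary case}
Let $\rho_-=\rho_+=\rho$ and $\sigma=1-\rho$, and define
$$\rho_c=\frac{\sqrt q}{\sqrt p+\sqrt q},\qquad \theta=\frac{q\sigma}{p\rho+q\sigma}.$$

\begin{cor}\label{c:stat}
In this case $A_1=\gamma(q\sigma^2-p\rho^2)/(p\rho+q\sigma)$, and
$$I(A)=\begin{cases}
\I^Z(A)+A\log\sigma+\gamma\rho&\text{for }A<\min\{A_1,A_*\},\\
A\log\theta+\gamma(1-\theta)&\text{for }A_1\le A<0,\\
A\log\frac{A}{\gamma\sigma}-A+\gamma\sigma&\text{for }A_*\le A\le\gamma,\\
\I^Z(A)-A\log\sigma-\gamma\rho&\text{for }A\ge\gamma .
\end{cases}$$

1. If $\rho<\rho_c$, then $0<A_*<A_1$, so the second line is absent. The function $I$ is continuous, and $I'(A_*-)>I'(A_*+)$.

2. If $\rho\ge\rho_c$, then $A_1\le0=A_*$ and $I(0-)-I(0)=|A_1|$. This jump is positive when $\rho>\rho_c$.

3. With $z_c=\sigma(\sqrt p-\sqrt\gamma)/(\sqrt p-\sigma\sqrt\gamma)$, the pressure is
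$$\lim_{N\to\infty}\frac1N\log\E\big[z^{X_N}\big]=\begin{cases}
\psi(z/\sigma)-\gamma\rho&\text{for }0<z\le z_c,\\
\gamma\sigma(z-1)&\text{for }z_c\le z\le1/\sigma,\\
\psi(\sigma z)+\gamma\rho&\text{for }z\ge1/\sigma .
\end{cases}$$
It is not differentiable at $z_c$.
\end{cor}

\subsection{Behavior under conditioning}
We return to general $\rho_\pm$. Label the particles $\cdots<x_{-1}(t)<x_0(t)<x_1(t)<\cdots$, with $x_0(t)=X_t$. The next result shows that the vacuum is a real feature of the conditioned system.

\begin{thm}\label{t:cond}
The following limits hold as $N\to\infty$.

1. If $A_*<A<\gamma\sigma_+$, then for all $L\ge1$ and $\delta>0$,
$$\P\big(|x_{-L}(0)|<\delta N\,\big|\,F_A\big)\to1.$$

2. If $A<A_*$, there are $K\ge1$ and $\delta>0$ such that
$$\P\big(x_K(u)-x_{-K}(u)>\delta N\text{ for all }u\le N\,\big|\,F_A\big)\to1.$$

3. If $A<\min\{A_1,A_*\}$, then for every $\delta>0$ and all sufficiently large fixed $L$,
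$$\P\Big(\Big|\frac{|x_{-L}(0)|}{N}-(\gamma\sigma_--A)\Big|<\delta\,\Big|\,F_A\Big)\to1 .$$
\end{thm}

\section{Preliminaries}\label{s:prelim}

Constants $C$ may change from line to line, and never depend on time.

\subsection{Gaps and comparisons}
Put $y_i=x_i-i$ and $\zeta_i=y_{i+1}-y_i\ge0$, so that $y_0=X$. We call $\zeta$ geometric$(s)$ if $P(\zeta\ge k)=s^k$. We write $\mu_s$ for the law of i.i.d.\ geometric$(s)$ variables $(\zeta_i)_{i\ge0}$. Under $\P$ the initial gaps are independent, geometric$(\sigma_+)$ for $i\ge0$ and geometric$(\sigma_-)$ for $i<0$. Let $\G$ be the sigma-field generated by the initial gaps with $i<0$.

Give each label a right clock of rate $p$ and a left clock of rate $q$. A ring of these clocks replaces $y_i$ by
$$\min\{y_i+1,y_{i+1}\}\qquad\text{or}\qquad\max\{y_i-1,y_{i-1}\},$$
respectively. On a bounded time interval, almost surely there are labels arbitrarily far in both directions whose clocks are silent. So this rule defines the process.

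The updates are monotone and commute with adding a constant. Hence two systems run with the same clocks keep their coordinatewise order. This remains true if we delete all particles behind some label in the lower system. It also remains true if, in the upper system, we delete all particles ahead of some label or switch off a left clock. We refer to these facts as {\it comparison}.

We use three auxiliary systems.
\begin{itemize}
\item The {\it step system} has labels $i\le0$ and starts from $y_i=0$. The position of its leader is $Z_t$.
\item The {\it free half-line} $\hat y$ has labels $i\ge0$.
\item The {\it one-way half-line} $\check y$ has labels $i\ge0$, and the left clock of label $0$ is switched off.
\end{itemize}
Unless stated otherwise, the half-lines start from the true initial positions. Then $X_t\le Z_t$, and $\hat y_i(t)\le y_i(t)\le\check y_i(t)$ for $i\ge0$.

\subsection{Product eigenmeasures}
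Let $r$ be the left jump rate of label $0$ in a half-line, so $r=q$ or $r=0$. For $s\in(0,1)$ and $z>0$, define
\begin{equation}\label{phi}
\phi_i=s+\Big(\frac r{qz}-s\Big)\tau^{i+1}>0,\qquad\Phi(\zeta)=\prod_{i\ge0}(\phi_i/s)^{\zeta_i}.
\end{equation}
The product converges $\mu_s$-almost surely.

\begin{lem}\label{l:eigen}
Start either half-line with $y_0(0)=0$ and gap law $\mu_s$. For measurable $g\ge0$,
\begin{equation}\label{eigen}
E\big[\Phi(\zeta(0))\,z^{y_0(t)}g(\zeta(t))\big]=e^{\gamma s(z-1)t}\int\Phi g\,d\mu_s .
\end{equation}
For the free half-line and $z\ge1/s$, we also have
\begin{equation}\label{flat}
E\big[z^{y_0(t)}\big]\ge e^{\{\psi(sz)+\gamma(1-s)\}t}.
\end{equation}
\end{lem}

\begin{proof}
\step1 Keep only the labels $0,\dots,M$, where $M\ge2$, and let particle $M$ jump only to the right, at rate $\gamma s$. The $M$ gaps form a Markov chain with bounded rates. In its rate matrix, multiply the off-diagonal entries for right and left jumps of particle $0$ by $z$ and $1/z$. The resulting matrix $G$ satisfies
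$$e^{tG}(\zeta,\zeta')=E_\zeta\big[z^{y_0(t)};\,\zeta(t)=\zeta'\big].$$

For the moment let $\phi_{-1}\ge0$ be arbitrary, and put $\phi_i=s+(\phi_{-1}-s)\tau^{i+1}$. Then $p\phi_i-q\phi_{i-1}=\gamma s$. Let $m(\zeta)=\prod_{i=0}^{M-1}\phi_i^{\zeta_i}$. Every transition increases exactly one gap, except for a right jump of particle $0$. Sorting the transitions into $\zeta$ accordingly gives
$$\frac{(mG)(\zeta)}{m(\zeta)}=pz\phi_0-r-\gamma s+\sum_{i=0}^{M-1}\one(\zeta_i\ge1)\frac{d_i}{\phi_i},$$
where
\begin{align*}
d_0&=r/z+p\phi_1-\phi_0=r/z-q\phi_{-1},\\
d_i&=q\phi_{i-1}+p\phi_{i+1}-\phi_i=0\qquad(0<i<M-1),\\
d_{M-1}&=q\phi_{M-2}+\gamma s-p\phi_{M-1}=0 .
\end{align*}
The choice $\phi_{-1}=r/(qz)$ gives $mG=\gamma s(z-1)m$. If $r=q$ and $sz\ge1$, the choice $\phi_{-1}=s$ gives $d_0\le0$, and hence $mG\ge\{\psi(sz)+\gamma(1-s)\}m$.

Adding a multiple of the identity to $G$ makes all its entries nonnegative. By the exponential series and Tonelli's theorem, both relations pass to $e^{tG}$, even if $m$ is not summable. This proves \eqref{eigen} and \eqref{flat} for the finite system, with the product $\Phi$ restricted to $i<M$.

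\step2 Choose $L$ so large that $\phi_i<1$ for $i\ge L$, and let $g$ be the indicator of $\{\zeta_i=k_i,\ i<L\}$. Because of the silent labels, the motion of labels $0,\dots,L$ on $[0,t]$ agrees with that in the half-line for all large $M$.

Let $R$ count the rings of these labels in $[0,t]$. When $g(\zeta(t))=1$, we have $|y_0(t)|\le R$ and $\zeta_i(0)\le k_i+R$ for $i<L$. So the integrand on the left of \eqref{eigen} is bounded, uniformly in $M>L$, by the integrable variable
$$C^{1+R}\prod_{i\ge L}\max\{1,\phi_i/s\}^{\zeta_i(0)}.$$
Dominated convergence on both sides gives \eqref{eigen} for these indicators. They determine the two sigma-finite measures in \eqref{eigen}, so the identity holds for all $g$. Inequality \eqref{flat} passes to the limit since $z^{y_0(t)}\le z^R$.
\end{proof}

If all $\phi_i<1$, then $\Phi\mu_s$ is a multiple of the law of independent geometric$(\phi_i)$ gaps. Started from that law, the half-line satisfies
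\begin{equation}\label{mgf}
E\big[z^{y_0(t)-y_0(0)}\big]=e^{\gamma s(z-1)t}.
\end{equation}
For the one-way half-line, $\phi_i=s(1-\tau^{i+1})$ does not depend on $z$. The displacement is then Poisson with mean $\gamma st$. This is the form of Burke's theorem that underlies \cite{FF1}.

\subsection{Strings}\label{s:strings}
For $w\in(0,1)$ and $n\ge2$, let
$$\beta_k=1+\Big(\frac1w-1\Big)\frac{\tau^{-k}-1}{\tau^{-n}-1}\quad(0\le k\le n),\qquad z_k=\frac{\beta_{k-1}}{\beta_k}\quad(1\le k\le n).$$
The $\beta_k$ increase from $1$ to $1/w$ and satisfy $p\beta_{k-1}+q\beta_{k+1}=\beta_k$. Hence
\begin{equation}\label{string}
0<z_k<1,\qquad\prod_{k=1}^nz_k=w,\qquad pz_k+\frac q{z_{k+1}}=1\quad(k<n).
\end{equation}
As $n\to\infty$, we have $z_1\to1$ and
\begin{equation}\label{stringlim}
pz_n\to q+\gamma w,\qquad\sum_{k=1}^n\psi(z_k)=pz_n+\frac q{z_1}-1\to\gamma(w-1).
\end{equation}

\subsection{Duality functions}\label{s:dual}
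Given any $z_1,\dots,z_m>0$ and labels $\bi=(i_1<\dots<i_m)$, put
$$W_\bi=\prod_{k=1}^m\tau^{-i_k}z_k^{x_{i_k}} .$$
Writing $\mathcal L$ also for the generator of the labeled process, we have
\begin{equation}\label{LW}
\mathcal LW_\bi=\sum_{k=1}^m\big\{\psi(z_k)W_\bi+a_{\bi,k}-b_{\bi,k}\big\},
\end{equation}
where the blocked jumps contribute
$$a_{\bi,k}=p(1-z_k)\one(\zeta_{i_k}=0)W_\bi,\qquad b_{\bi,k}=q(z_k^{-1}-1)\one(\zeta_{i_k-1}=0)W_\bi .$$
Let $e_k$ be the $k$th unit vector. If $\bi+e_k$ is increasing and $\zeta_{i_k}=0$, then $W_{\bi+e_k}=(z_k/\tau)W_\bi$. Thus
\begin{align}
a_{\bi,k}&=b_{\bi+e_k,k}&&\text{if $\bi+e_k$ is increasing},\label{cancel1}\\
a_{\bi,k}-b_{\bi,k+1}&=\Big(1-pz_k-\frac q{z_{k+1}}\Big)\one(\zeta_{i_k}=0)W_\bi&&\text{if $i_{k+1}=i_k+1$}.\label{cancel2}
\end{align}

Counting clock rings gives $E\sup_{u\le t}W_\bi(u)\le e^{Ct}EW_\bi(0)$, and the terms in \eqref{LW} are bounded by $CW_\bi$. Here $C$ does not depend on $\bi$. So Dynkin's formula applies to any sum $H$ of the $W_\bi$ with $EH(0)<\infty$, and the terms of $\mathcal LH$ may be rearranged.

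For example, in the step system take $m=1$, $z_1=c\ge1$ and $H=\sum_{i\le0}W_i$. By \eqref{cancel1}, $\mathcal LH=\psi(c)H$. Since $H\ge c^{Z}$,
\begin{equation}\label{stepbound}
E\big[c^{Z_t}\big]\le Ce^{\psi(c)t}\qquad(c\ge1).
\end{equation}

\subsection{Shape of the rate function}
We will use the identities
\begin{equation}\label{ids}
\psi(\kappa(s))=\gamma s(\kappa(s)-1),\qquad J_1(A)-J_s(A)=A\log s+\gamma(1-s).
\end{equation}
The last expression is positive when $0\le A\le\gamma s$ and $s<1$. From \eqref{V} and \eqref{ids},
\begin{equation}\label{VA2}
V(A_2)=\begin{cases}\gamma\rho_-+A_2\log\sigma_-+J_{\sigma_+}(A_2)&\text{if }\sigma_+\le\sigma_-,\\ J_1(A_2)&\text{if }\sigma_-\le\sigma_+.\end{cases}
\end{equation}

\begin{lem}\label{l:shape}
The function $\Delta=V-J_{\sigma_+}$ is strictly concave on $[0,A_2]$, and $\Delta(A_2)>0$. Hence $A_*$ is well defined, $V<J_{\sigma_+}$ on $(-\infty,A_*)$, and $V>J_{\sigma_+}$ on $(A_*,A_2]$.

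The function $I$ has compact level sets and is not convex. It is strictly decreasing on $(-\infty,\gamma\sigma_+]$ and strictly increasing on $[\gamma\sigma_+,\infty)$.
\end{lem}

\begin{proof}
Since $A_2<\gamma\sigma_*$, \eqref{ids} and \eqref{VA2} give $\Delta(A_2)>0$. Next,
$$V'(A)=\log\big(\sigma_-\min\{c_A,\kappa_*\}\big)<0,\qquad\Delta'(A)=\log\frac{\gamma\sigma_+\sigma_-\min\{c_A,\kappa_*\}}A .$$
The ratio $c_A/A$ decreases strictly for $A>0$, so $\Delta$ is strictly concave. The claims about its sign follow.

Monotonicity and compactness of the level sets follow from the formulas and from $I(A_*-)\ge I(A_*)$. If $A_*>0$, then $\Delta'(A_*)>0$, so $I$ has a concave corner. If $A_*=0$, then $I$ is finite everywhere but $I'(0+)=-\infty$. In neither case is $I$ convex.
\end{proof}

\section{Lowerbounds}\label{s:lb}

\subsection{The Poisson strategy}
\begin{prop}\label{p:lbP}
For $0\le A\le\gamma\sigma_+$,
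$$\liminf_{N\to\infty}\frac1N\log\P(F_A)\ge\liminf_{N\to\infty}\frac1N\log\P\big(\check y_0(N)\le AN\big)\ge-J_{\sigma_+}(A).$$
\end{prop}

\begin{proof}
The first inequality is comparison. Now take $r=0$ and $s=\sigma_+$ in \eqref{phi}. Then $\Phi\le1$, and $\int\Phi\,d\mu_s=\prod_i\rho_+/(1-\phi_i)>0$. By the remark after \eqref{mgf}, the law of $\check y_0(N)$ is bounded below by a positive constant times the Poisson law with mean $\gamma\sigma_+N$. Stirling's formula finishes the proof.
\end{proof}

\subsection{Restraining a front}
\begin{lem}\label{l:hold}
For $w\in(0,1)$ and $\delta>0$,
$$\liminf_{N\to\infty}\frac1N\log P\big(Z_u\le\gamma wu+\delta N\text{ for all }u\le N\big)\ge-J_1(\gamma w).$$
\end{lem}

\begin{proof}
Keep the first $n$ particles of the step system, relabel them $1,\dots,n$ from left to right, and switch off the left clock of particle $1$. By comparison, $Z\le y_n$. With the string of Section \ref{s:strings}, relation \eqref{string} shows that
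$$\mathcal M_t=e^{-p(z_n-1)t}\prod_{k=1}^nz_k^{y_k(t)}$$
is a mean one martingale. Under the tilted law $Q$, particle $k$ has right rate $pz_k$ and, if $k\ge2$, left rate $q/z_k$.

Under $Q$ the gaps $\zeta_1,\dots,\zeta_{n-1}$ form an irreducible open Jackson network. Put
$$\chi_k=w\beta_k\frac{1-\tau^k}{1-\tau^n},\qquad v_n=\frac{\gamma w}{1-\tau^n}.$$
Then $\chi_0=0$, $\chi_n=1$, and $0<\chi_k<1$ for $0<k<n$. Direct substitution gives
$$pz_k\chi_k-\frac q{z_k}\chi_{k-1}=v_n\qquad(1\le k\le n).$$
These relations imply the traffic equations of the network. So it is positive recurrent, with independent geometric$(\chi_k)$ stationary marginals \cite[Chapter 2]{Kelly}. They also say that every particle has stationary velocity $v_n$.

By the ergodic theorem, for each $\epsilon>0$ the event
$$\Omega=\Big\{\max_k\sup_{u\le N}|y_k(u)-v_nu|\le\epsilon N\Big\}$$
has $Q$-probability tending to $1$. If $v_n-\gamma w+\epsilon<\delta$, it implies the event in the lemma. Also,
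$$P(\Omega)=E_Q\big[\mathcal M_N^{-1};\Omega\big]\ge e^{p(z_n-1)N}w^{-(v_n-\epsilon)N}Q(\Omega).$$
Let $N\to\infty$, then $\epsilon\downarrow0$ and $n\to\infty$. By \eqref{stringlim}, the exponent tends to $\gamma(w-1)-\gamma w\log w=-J_1(\gamma w)$.
\end{proof}

\subsection{The vacuum strategy}
\begin{prop}\label{p:lbV}
For $A\le A_2$, we have $\liminf_{N\to\infty}\frac1N\log\P(F_A)\ge-V(A)$.
\end{prop}

\begin{proof}
\step1 Fix $a\le A_1$, $0\le\alpha\le\alpha'\le1$ and $\delta>0$. Put $t_0=\alpha N$ and $t_1=\alpha'N$. The tagged particle will be held by the particles ahead until $t_0$, travel alone until $t_1$, and then lead a restrained front. For $t_0\le u\le t_1$, define
$$f(u)=A_2t_0+a(u-t_0),\qquad\ell=\lceil\gamma\sigma_-t_1-f(t_1)+3\delta N\rceil.$$
Here $\ell>0$ because $a<A_2<\gamma\sigma_-$.

Let $Z^-$ be the leader of a step system on the labels $i\le-1$, started at time $0$. Let $S$ be the free walk driven by the clocks of label $0$, started at time $t_0$ from $\lfloor A_2t_0\rfloor$. Let $Z'$ be the leader of a step system on the labels $i\le0$, started at time $t_1$. Consider the events
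\begin{align*}
\Omega_1&=\{\zeta_{-1}(0)\ge\ell\},\\
\Omega_2&=\{Z^-_u\le\gamma\sigma_-u+\delta N\text{ for }u\le t_1\},\\
\Omega_3&=\{\check y_0(t_0)\le A_2t_0\},\\
\Omega_4&=\{|S_u-f(u)|\le\delta N\text{ for }t_0\le u\le t_1\},\\
\Omega_5&=\{Z'_N\le A_2(N-t_1)+\delta N\}.
\end{align*}
They depend on disjoint sets of initial gaps and clock rings, so they are independent.

\step2 Suppose all five events occur. At time $t_0$, comparison puts the labels $i\le-1$ below the first step system shifted by $-\ell$, and puts label $0$ below $S_{t_0}$. For $t_0\le u\le t_1$, since $a<\gamma\sigma_-$,
$$Z^-_u-\ell\le f(t_1)-\gamma\sigma_-(t_1-u)-2\delta N\le f(u)-2\delta N<S_u .$$
So the shifted step system and $S$ never block each other on $[t_0,t_1]$. Together they form an exclusion process on the labels $i\le0$. By comparison, $X_{t_1}\le S_{t_1}$ and $X_N\le X_{t_1}+Z'_N$. Therefore
$$X_N/N\le(\alpha'-\alpha)a+(\alpha+1-\alpha')A_2+2\delta .$$

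\step3 We have $\P(\Omega_1)=\sigma_-^\ell$. Lemma \ref{l:hold} applies to $\Omega_2$ and $\Omega_5$, and Proposition \ref{p:lbP} applies to $\Omega_3$. Tilting the rates of $S$ to $pc_a$ and $q/c_a$ shows that $\Omega_4$ costs at most $(\alpha'-\alpha)\I^Z(a)$. Since $J_1(\gamma\sigma_-)=\gamma\sigma_-\log\sigma_-+\gamma\rho_-$, the total cost is at most
$$\alpha\big\{\gamma\rho_-+A_2\log\sigma_-+J_{\sigma_+}(A_2)\big\}+(\alpha'-\alpha)V(a)+(1-\alpha')J_1(A_2)+3\delta|\log\sigma_-| .$$

If $A\le A_1$, take $a=A$ and $(\alpha,\alpha')=(0,1)$. Otherwise write $A=\lambda A_1+(1-\lambda)A_2$ and take $a=A_1$. In this case choose $(\alpha,\alpha')=(1-\lambda,1)$ if $\sigma_+\le\sigma_-$, and $(\alpha,\alpha')=(0,\lambda)$ if not. By \eqref{VA2} and the linearity of $V$ on $[A_1,A_2]$, in all cases
$$\liminf_{N\to\infty}\frac1N\log\P(F_{A+2\delta})\ge-V(A)-3\delta|\log\sigma_-| .$$
Replace $A$ by $A-2\delta$ and let $\delta\downarrow0$.
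\end{proof}

\section{Upperbounds}\label{s:ub}

Write $\Lambda_+(z)=\gamma\sigma_+(z-1)$. For $K\ge1$ and $\delta>0$, define
$$D_u=y_K(u)-y_{-K}(u),\qquad\Con_{K,\delta}=\{D_u\le\delta N\text{ for some }u\le N\}.$$
We call $\Con_{K,\delta}$ the {\it contact} event, and estimate $F_A$ on it and off it separately.

\subsection{A bound for the free half-line}
\begin{lem}\label{l:Kth}
Let $0<z<1$, and take $r=q$ and $s=\sigma_+$ in \eqref{phi}. Suppose $K\ge0$ satisfies $\phi_K<1$. There is $C=C(z,K)$ such that, for all $t\ge0$ and every nonincreasing measurable function $g\ge0$ of $(\zeta_i)_{i\ge K}$,
$$\E\big[z^{\hat y_K(t)}g(\hat\zeta(t))\big]\le Ce^{\Lambda_+(z)t}\int g\,d\mu_{\sigma_+}.$$
The hypothesis holds for all large $K$. It holds for $K=0$ when $z>\kappa(\sigma_+)$.
\end{lem}

\begin{proof}
The $\phi_i$ decrease from below $1/z$ to $\sigma_+$, so $\Phi\ge1$. Write $\hat y_K=\hat y_0+\sum_{i<K}\hat\zeta_i$. By \eqref{eigen}, the left side is at most
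$$e^{\Lambda_+(z)t}\prod_{i<K}\frac{\rho_+}{1-z\phi_i}\ \prod_{i\ge K}\frac{\rho_+}{1-\phi_i}\ \int g\,d\mu',$$
where under $\mu'$ the gaps with $i\ge K$ are independent and geometric$(\phi_i)$. Both products are finite. Since $\mu'$ stochastically dominates $\mu_{\sigma_+}$ on these gaps, $\int g\,d\mu'\le\int g\,d\mu_{\sigma_+}$. Finally, $\phi_0<1$ is equivalent to $q/z<p-\gamma\sigma_+$.
\end{proof}

\subsection{Contact forces the Poisson cost}
\begin{prop}\label{p:contact}
Let $A\le\gamma\sigma_+$, and let $B<J_{\sigma_+}(A)$ be a real number. There are $K\ge1$, $\delta>0$ and a nonrandom $N_0$ such that
$$\P(F_A\cap\Con_{K,\delta}\,|\,\G)\le e^{-BN}\qquad(N\ge N_0).$$
\end{prop}

\begin{proof}
Choose $z\in(0,1)$ with $A\log z-\Lambda_+(z)>B$. Then choose $K\ge1$ as in Lemma \ref{l:Kth}.

\step1 We claim that, uniformly in $0\le u\le N$,
\begin{equation}\label{contact}
\E\big[z^{X_N+D_u}\,\big|\,\G\big]\le Ce^{\Lambda_+(z)N}.
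\end{equation}
For $|i|\le K$ we have $y_i(u)+D_u\ge y_K(u)\ge\hat y_K(u)$. For $i>K$ we have $y_i(u)+D_u\ge\hat y_i(u)$. Let $y'$ be the system on the labels $i\ge-K$, started at time $u$ from
$$y'_i(u)=\hat y_{\max\{i,K\}}(u).$$
By comparison, $X_N+D_u\ge y'_0(N)$. Moreover, $y'$ is independent of $\G$.

Given the past at time $u$, the expectation of $z^{y'_0(N)}$ has the form $z^{\hat y_K(u)}g(\hat\zeta(u))$. The function $g$ depends on the gaps with $i\ge K$, and it is nonincreasing by comparison. Shifting the labels by $K$ and using Lemma \ref{l:Kth},
\begin{align*}
\int g\,d\mu_{\sigma_+}&=\E\big[z^{\hat y_K(N-u)}\,\big|\,\zeta_0(0)=\dots=\zeta_{2K-1}(0)=0\big]\\
&\le\rho_+^{-2K}Ce^{\Lambda_+(z)(N-u)}.
\end{align*}
A second application of Lemma \ref{l:Kth}, at time $u$, proves \eqref{contact}.

\step2 On $\Con_{K,\delta}$ there is an integer $u\in[0,N]$ such that either $D_u\le2\delta N$, or the labels $\pm K$ have more than $\delta N$ rings in $[u,u+1]$. The second alternative has superexponentially small probability and is independent of $\G$. By \eqref{contact}, the first alternative and $F_A$ together have conditional probability at most
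$$C(N+1)z^{-(A+2\delta)N}e^{\Lambda_+(z)N}.$$
Taking $\delta$ small completes the proof.
\end{proof}

\subsection{Absence of contact forces the vacuum cost}
\begin{prop}\label{p:nocontact}
Let $w\in(0,1)$ and $0<c<\min\{\kappa(w),\kappa(\sigma_+)\}$. Let $K\ge1$ and $\delta,\epsilon>0$. There are nonrandom $L_0,N_0$ such that, for $L\ge L_0$ and $N\ge N_0$,
$$\E\big[(wc)^{X_N};\,\Con_{K,\delta}^c\,\big|\,\G\big]\le w^{x_{-L}(0)}\,e^{\{\gamma(w-1)+\psi(c)+\epsilon\}N}.$$
\end{prop}

\begin{proof}
\step1 Take the string $z_1,\dots,z_n$ of Section \ref{s:strings}, and append $z_{n+1}=c<1$. The inequality $c<\kappa(w)$ means that $q+\gamma w+q/c>1$. By \eqref{string} and \eqref{stringlim}, we can fix $n$ so large that
\begin{equation}\label{choice}
pz_k+\frac q{z_{k+1}}\ge1\quad(1\le k\le n),\qquad\lambda:=\sum_{k=1}^{n+1}\psi(z_k)\le\gamma(w-1)+\psi(c)+\frac\epsilon3 .
\end{equation}
Put $L_0=K+n-1$, and define
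$$\mathcal S=\{\bi:\ -L_0\le i_1<\dots<i_{n+1},\ \ i_n\le K,\ \ i_{n+1}\ge0\},\qquad H=\sum_{\bi\in\mathcal S}W_\bi .$$
The term $\bi=(-n,\dots,-1,0)$ shows that
\begin{equation}\label{Hlow}
H\ge\tau^{n(n+1)/2}(wc)^{x_0}.
\end{equation}
In the other direction, $H\le Cw^{x_{-L_0}}\sum_{i\ge0}\tau^{-i}c^{x_i}$. For $i\ge0$,
$$\E\big[c^{x_i(0)}\big]=\Big(\frac{\rho_+c}{1-\sigma_+c}\Big)^i,$$
and the ratio is less than $\tau$ exactly when $c<\kappa(\sigma_+)$. Hence
\begin{equation}\label{Hup}
\E[H(0)\,|\,\G]\le Cw^{x_{-L_0}(0)}<\infty .
\end{equation}

\step2 Sum \eqref{LW} over $\mathcal S$. All the terms $a_{\bi,k}$ and $b_{\bi,k}$ are nonnegative, since $z_k<1$. We pair them as follows.
\begin{itemize}
\item If $k\le n$ and $i_{k+1}=i_k+1$, pair $a_{\bi,k}$ with $b_{\bi,k+1}$. Their difference is nonpositive by \eqref{cancel2} and \eqref{choice}.
\item Otherwise $\bi+e_k$ is increasing, and it lies in $\mathcal S$ unless $k=n$ and $i_n=K$. When it lies in $\mathcal S$, pair $a_{\bi,k}$ with $b_{\bi+e_k,k}$. These cancel by \eqref{cancel1}.
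\end{itemize}
A term $b_{\bi',k}$ can be used in the first way only if $i'_{k-1}=i'_k-1$, and in the second way only if this fails. So no term is used twice. Dropping the unused $b$ terms leaves
$$\mathcal LH\le\lambda H+\sum_{\bi\in\mathcal S:\,i_n=K}W_\bi .$$

\step3 The last sum is small when $D=y_K-y_{-K}$ is large. For $\bi\in\mathcal S$ with $i_n=K$, let
$$\mathbf j=(-L_0,-L_0+1,\dots,-K,\,i_{n+1})\in\mathcal S.$$
Then $j_k\le i_k\le j_k+2K$ for $k\le n$, and $x_{i_n}-x_{j_n}\ge D$. Thus $W_\bi\le\tau^{-2Kn}z_n^DW_{\mathbf j}$. At most $(2K+n)^n$ tuples $\bi$ give the same $\mathbf j$. Therefore
$$\mathcal LH\le(\lambda+Cz_n^D)H .$$

Let $T$ be the first time that $D_u\le\delta N$. For large $N$ we have $Cz_n^{\delta N}\le\epsilon/3$. Then $e^{-(\lambda+\epsilon/3)(u\wedge T)}H(u\wedge T)$ is a nonnegative supermartingale given $\G$. Since $\Con_{K,\delta}^c=\{T>N\}$, the result for $L=L_0$ follows from \eqref{choice}, \eqref{Hlow} and \eqref{Hup}. The right side of the proposition increases with $L$.
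\end{proof}

\subsection{The upper bound for $F_A$}\label{s:ubend}
We now show that
\begin{equation}\label{ub}
\limsup_{N\to\infty}\frac1N\log\P(F_A)\le-I(A)\qquad(A\le\gamma\sigma_+).
\end{equation}
Put $A_3=\gamma\sigma_+\kappa(\sigma_+)\ge A_2$.

Suppose first that $A_3\le A\le\gamma\sigma_+$. Use $X_N\ge\hat y_0(N)$ and Lemma \ref{l:Kth} with $K=0$ and $g=1$. Optimizing Chebyshev's inequality over $z\in(\kappa(\sigma_+),1)$ gives
\begin{equation}\label{easy}
\P(F_A\,|\,\G)\le\P\big(\hat y_0(N)\le AN\big)\le e^{-NJ_{\sigma_+}(A)+o(N)},
\end{equation}
which proves \eqref{ub} in this range.

Now let $A<A_3$. If $w>\sigma_-$, then $\E[w^{x_{-L}(0)}]<\infty$. So Proposition \ref{p:nocontact} gives, for all $K$ and $\delta$,
$$\limsup_{N\to\infty}\frac1N\log\P(F_A\setminus\Con_{K,\delta})\le-\big\{A\log(wc)-\gamma(w-1)-\psi(c)\big\}.$$
If $A\le A_2$, let $w\downarrow\sigma_-$ and optimize over $c<\kappa_*$. The expression in braces becomes $V(A)$.

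If $A_2<A<A_3$, then $\sigma_-<\sigma_+$. Choose $w\in(\sigma_-,\sigma_+)$ with $\gamma w\kappa(w)=A$, and let $c\uparrow\kappa(w)$. By \eqref{ids}, the expression becomes $J_1(A)$, which exceeds $J_{\sigma_+}(A)$. Thus
\begin{equation}\label{off}
\limsup_{N\to\infty}\frac1N\log\P(F_A\setminus\Con_{K,\delta})\le\begin{cases}-V(A)&\text{for }A\le A_2,\\-J_1(A)&\text{for }A_2<A<A_3.\end{cases}
\end{equation}
Together with Proposition \ref{p:contact} and Lemma \ref{l:shape}, this proves \eqref{ub}.

\section{The upper tail}\label{s:upper}

For equal densities this tail is due to \cite{SV}. The following short argument covers any density behind the tagged particle. In this section $\sigma=\sigma_+$ and $\rho=\rho_+$.

\begin{prop}\label{p:pressure}
For $z>1$, the limit $\Lambda(z)=\lim_{N\to\infty}\frac1N\log\E[z^{X_N}]$ exists. It equals $\gamma\sigma(z-1)$ for $z\le1/\sigma$, and $\psi(\sigma z)+\gamma\rho$ for $z\ge1/\sigma$.
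\end{prop}

\begin{proof}
\step1 For the upper bound, fix $s\in(\sigma,1)$ and $K\ge1$ with $s(1-\tau^K)\ge\sigma$. Build a one-way half-line $y'$ on the labels $i\ge1$, with $y'_1(0)=y_K(0)$ and independent geometric$(s(1-\tau^i))$ gaps $\zeta'_i$. Couple these so that $\zeta'_i\ge\zeta_i(0)$ for $i\ge K$, independently of $y_K(0)$. Then $y'_i(0)\ge y_i(0)$ for all $i\ge1$. By comparison and \eqref{mgf},
$$X_N\le y_1'(N)=y_K(0)+\Pi,$$
where $\Pi$ is Poisson with mean $\gamma sN$.

Also $X_N\le Z_N$. The variables $y_K(0)$, $\Pi$ and $Z_N$ are independent, since $Z$ uses only the clocks of the labels $i\le0$. For $1\le w<1/\sigma$ and $c\ge1$, \eqref{stepbound} gives
$$\E\big[(wc)^{X_N}\big]\le Ce^{\{\gamma s(w-1)+\psi(c)\}N}.$$
Take $c=z/w$, and let $s\downarrow\sigma$ and $w\uparrow\min\{z,1/\sigma\}$.

\step2 For $z\ge1/\sigma$, the lower bound follows from $X_N\ge\hat y_0(N)$ and \eqref{flat}.

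For $1<z<1/\sigma$, fix $s\in(0,\sigma)$ and take $r=q$ in \eqref{phi}. The $\phi_i$ decrease to $s$, and $z\phi_i<1$. Choose $K$ with $\phi_K\le\sigma$. Build a free half-line $y'$ with independent geometric$(\phi_i)$ gaps $\zeta_i'$ and with $y'_K(0)=0$. Couple so that $\zeta'_i\le\zeta_i(0)$ for $i\ge K$, with $\zeta'_0,\dots,\zeta'_{K-1}$ independent of the true process. Then $y'_i(0)\le y_i(0)$ for all $i\ge0$, so
$$y'_0(N)-y'_0(0)\le X_N+\sum_{i<K}\zeta'_i .$$
Each $E[z^{\zeta_i'}]$ is finite. So \eqref{mgf} gives $e^{\gamma s(z-1)N}\le C\,\E[z^{X_N}]$. Let $s\uparrow\sigma$.
\end{proof}

The function $\lambda\mapsto\Lambda(e^\lambda)$ is differentiable and strictly convex on $(0,\infty)$, and its derivative has range $(\gamma\sigma,\infty)$. Under the law tilted by $e^{\lambda X_N}$, the ratio $X_N/N$ therefore converges in probability to the derivative at $\lambda$. The usual Chebyshev and change of measure bounds \cite[Section 2.3]{DZ} give
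\begin{equation}\label{uppertail}
\lim_{N\to\infty}\frac1N\log\P(E_A)=-\sup_{z>1}\{A\log z-\Lambda(z)\}=-I(A)\qquad(A>\gamma\sigma).
\end{equation}

\section{Proofs of the main results}\label{s:proofs}

\subsection{Proof of Theorem \ref{t:main}}
The limit for $F_A$ follows from Propositions \ref{p:lbP} and \ref{p:lbV} and from \eqref{ub}. The limit for $E_A$ is \eqref{uppertail}. Goodness and nonconvexity of $I$ are in Lemma \ref{l:shape}.

A closed set that omits $\gamma\sigma_+$ is covered by at most two closed half-lines, ending at its points nearest to $\gamma\sigma_+$. The upper bound for closed sets follows.

For $A<\gamma\sigma_+$ and $\delta>0$, we have $I(A-\delta)>I(A)$. Hence
$$\P(A-\delta<X_N/N\le A)=\P(F_A)-\P(F_{A-\delta})=e^{-NI(A)+o(N)}.$$
The same argument applies to $A>\gamma\sigma_+$, and neighborhoods of $\gamma\sigma_+$ have probability tending to $1$. This gives the lower bound for open sets. \qed

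\subsection{Proof of Corollary \ref{c:stat}}
Here $\kappa_*=q/(p\rho+q\sigma)$, so $\sigma\kappa_*=\theta$ and $A_2=\gamma\theta$. Substitution gives the stated value of $A_1$, which is positive exactly when $\rho<\rho_c$. It also gives
$$V(A)=A\log\theta+\gamma(1-\theta)\quad(A\ge A_1),\qquad\gamma(1-\theta)-\gamma\sigma=-A_1 .$$

If $\rho\ge\rho_c$, then $\Delta(0)=-A_1\ge0$, which proves part 2. If $\rho<\rho_c$, then $0<A_1<\gamma\sigma\theta$, and
\begin{align*}
\Delta(0)&=(\sqrt p-\sqrt q)^2+\gamma\rho-\gamma\sigma=2\gamma(\rho-\rho_c)<0,\\
\Delta(A_1)&=A_1\log(\gamma\sigma\theta/A_1)>0 .
\end{align*}
With Lemma \ref{l:shape}, this proves part 1 and the formula for $I$.

For part 3, the case $z>1$ is Proposition \ref{p:pressure}. Let $z\le1$. Since $|X_N|$ is at most a Poisson variable of mean $N$, Varadhan's lemma \cite[Theorem 4.3.1]{DZ} applies. It shows that the pressure equals
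$$\max\Big\{\gamma\sigma(z-1),\ \sup_{A\le A_2}\{A\log z-V(A)\}\Big\}.$$
For $z\ge\theta$ the supremum is attained at $A_2$, and it is strictly smaller than the first entry because $\Delta(A_2)>0$. For $z\le\theta$ it equals $\psi(c)-\gamma\rho$, where $c=z/\sigma$. Finally,
$$c\big\{\psi(c)-\gamma\rho-\gamma\sigma(\sigma c-1)\big\}=(p-\gamma\sigma^2)c^2-2(p-\gamma\sigma)c+q .$$
This quadratic is positive at $0$ and negative at $\theta/\sigma$. Its only root between these points is $z_c/\sigma$, and the root is simple. \qed

\subsection{Proof of Theorem \ref{t:cond}}
For part 1, the event $\Gamma=\{|x_{-L}(0)|\ge\delta N\}$ lies in $\G$. For some $\epsilon>0$, it has probability at most $e^{-2\epsilon N}$ for large $N$. If $A\ge A_3$, then \eqref{easy} shows that $\P(F_A\cap\Gamma)$ is exponentially smaller than $\P(F_A)$.

If $A<A_3$, apply Proposition \ref{p:contact} with $B=J_{\sigma_+}(A)-\epsilon$. The part of $F_A\cap\Gamma$ with contact has probability at most $e^{-(I(A)+\epsilon)N}$. The part without contact is negligible by \eqref{off}, whose rate exceeds $I(A)$ when $A>A_*$.

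For part 2, apply Proposition \ref{p:contact} with $V(A)<B<J_{\sigma_+}(A)$. Call the resulting contact event $\Con$. Then $\P(\Con\,|\,F_A)\to0$, as required.

For part 3, note that $c_A<\kappa_*$. So Proposition \ref{p:nocontact} applies with $c=c_A$ and $w=\sigma_-e^{\pm h}$, for small $h>0$. Since $\P(|x_{-L}(0)|=k)\le Ck^L\sigma_-^k$, it gives
\begin{align*}
&\P\big(F_A\setminus\Con,\ |x_{-L}(0)|=k\big)\\
&\qquad\le Ck^L\exp\Big\{-NV(A)+N\big(\epsilon+O(h^2)\big)\mp h\big(k-(\gamma\sigma_--A)N\big)\Big\}.
\end{align*}
Sum over $k\ge(\gamma\sigma_--A+\delta)N$ using the upper sign, and over $k\le(\gamma\sigma_--A-\delta)N$ using the lower sign. Choose $h$ and then $\epsilon$ so that $\epsilon+O(h^2)<h\delta/2$. For every $L$ beyond the corresponding values of $L_0$, both sums are exponentially smaller than $\P(F_A)=e^{-NV(A)+o(N)}$. \qed

\end{document}
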